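\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\tm}{\tilde m}
\newcommand{\tb}{\tilde b}
\newcommand{\te}{\tilde\eta}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Standing accretion shocks]{Radial Stability and Dipolar Instability
of Standing Accretion Shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the standing accretion shock instability for the three dimensional
Euler equations with $\gamma=4/3$ and the gravity of a point mass. For a shock
of any strength around a sufficiently small accretor, there are exact sloshing
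and spiral solutions which leave the steady state at an exponential rate. For a
shock in cold free fall, small radial perturbations decay exponentially,
whatever the size of the accretor. The proofs rest on a dissipation identity
for the linearized problem, on the growth of entropy waves near the center, and
on a convergent expansion in exponentials.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Where it is smooth, the flow of a polytropic gas toward a point mass obeys
\begin{equation}\label{euler}
\begin{aligned}
&\rho_t+\operatorname{div}(\rho\bu)=0,\qquad S_t+\bu\cdot\nabla S=0,\qquad
p=\rho^\gamma e^S,\\
&\rho(\bu_t+\bu\cdot\nabla\bu)+\nabla p=-\frac{\mu\rho}{r^2}\,\theta .
\end{aligned}
\end{equation}
The unknowns $\rho,\bu,p,S$ are the density, velocity, pressure and entropy,
$(r,\theta)\in(0,\infty)\times S^2$ are polar coordinates, and $\mu>0$. We take
$\gamma=4/3$, the usual value in supernova models. The {\it sound speed} is
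$c:=\sqrt{\gamma p/\rho}$.

Mass, momentum and energy are conserved across a shock. Let $v$ be the normal
velocity relative to the shock, and mark the upstream and downstream sides by
$-$ and $+$. Then the tangential velocity is continuous, and
\begin{equation}\label{RH}
\rho_+v_+=\rho_-v_-,\qquad \rho_+=\frac{7\rho_-}{1+6c_-^2/v_-^2},\qquad
p_+=\frac{6\rho_-v_-^2-p_-}{7}.
\end{equation}
A steady radial inflow $\bu=u(r)\theta$, $u<0$, satisfies
\begin{equation}\label{steady}
\rho ur^2=\text{const},\qquad S=\text{const},\qquad
\frac{u^2}{2}+3c^2-\frac{\mu}{r}=B.
\end{equation}
We allow the upstream pressure to vanish. The case $p_-=0$,
$u_-=-\sqrt{2\mu/r}$ is called {\it cold free fall}.

\begin{defn}
A {\it standing accretion shock} consists of a supersonic steady inflow outside
a sphere $r=r_s$ and a subsonic steady inflow inside it, joined by \eqref{RH}.
\end{defn}

The constant $B$ is the same on both sides. We assume that $4Br_s\le3\mu$,
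which includes free fall. The largest mass flux permitted by \eqref{steady} at
radius $r$ is proportional to $r^2(B+\mu/r)^{7/2}$, and this decreases on
$(0,r_s]$. So the subsonic flow extends to $r=0$, and also slightly beyond
$r_s$. We will see that its rate of deceleration at the center is
\[
k:=\lim_{r\to0}\frac{|u|}{r}=\Big(\frac3\mu\Big)^3\,\big(|u_+|r^2c_+^6\big)(r_s)>0 .
\]

The accretor is a ball of radius $r_*<r_s$, which absorbs gas at the steady
speed,
\begin{equation}\label{inner}
\bu\cdot\theta=u(r_*)\qquad\text{at}\quad r=r_* .
\end{equation}
The supersonic flow is held fixed, since no signal from the shock reaches it.
The problem is to solve \eqref{euler}, \eqref{RH}, \eqref{inner} in the region
$r_*<r<r_s+\zeta(t,\theta)$, where the displacement $\zeta$ of the shock is
unknown.

Blondin, Mezzacappa and DeMarino \cite{BMD} used this adiabatic flow, with a
leaky inner boundary, to model the stalled shock of a collapsing star. In their
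simulations radial perturbations died out, while non-radial ones grew into a
large dipolar sloshing. This is the {\it standing accretion shock instability}.
A spiral form was found in \cite{BM}. The accepted explanation is a cycle of
advected and acoustic waves \cite{F02,FGSJ}. The work closest to ours is that of
Foglizzo \cite{F24}, who reduced the adiabatic eigenvalue problem to a forced
oscillator and approximated it for large $r_s/r_*$. These studies rely on
computation or on formal approximation. We know of no proof of either
observation of \cite{BMD}.

Rigorous work on the long time behavior of standing shocks has concentrated on
nozzles. After the results on weak shocks in \cite{Liu,XY}, Rauch, Xie and Xin
\cite{RXX} proved the stability of isentropic shocks of any strength in
divergent quasi-one-dimensional nozzles. Their key step is an energy identity
in which both the shock and the exit dissipate. Flows with sonic points and
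time-periodic non-isentropic flows have since been treated in \cite{OS} and
\cite{QWYZ}. In several dimensions there are the short time theory of
\cite{Majda} and structural stability theorems for steady spherical shocks
\cite{LXY,Weng}. In this paper we adapt the identity of \cite{RXX} to accretion,
where entropy waves feed energy to the sound field, and we prove both
observations.

Split $\bu$ into radial and tangential parts and let
$U:=(\gamma^{-1}\log p,u_r,\bu_T,S)$, with steady subsonic value $\bar U(r)$.
For $r_*\le x\le r_s$ put
\begin{equation}\label{defV}
\chi(x):=\frac{x-r_*}{r_s-r_*},\quad r=x+\chi(x)\zeta(t,\theta),\quad
V(t,x,\theta):=U(t,r,\theta)-\bar U(r).
\end{equation}

\begin{thm}\label{T1}
Let the upstream flow be cold free fall, and let $0<r_*<r_s$ be arbitrary. There
are positive $\delta,\beta,C$ with the following property. If smooth radial
initial data satisfy the compatibility conditions of all orders and
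$\|V(0)\|_{H^2}+|\zeta(0)|\le\delta$, then the solution is smooth behind the
shock for all $t\ge0$, and
\[
\|V(t)\|_{H^2}+|\zeta(t)|\le Ce^{-\beta t}\big(\|V(0)\|_{H^2}+|\zeta(0)|\big).
\]
\end{thm}

Call $\lambda$ a {\it dipolar eigenvalue} if the linearized problem has a
solution proportional to $e^{\lambda t}$ with $\zeta=e^{\lambda t}a\cdot\theta$,
$a\in\mathbb C^3\setminus\{0\}$.

\begin{thm}\label{T2}
Consider a standing accretion shock of any strength with $4Br_s\le 3\mu$.

{\rm(i)} For every $\omega\in\mathbb R$ and $\delta>0$ there is $r_0>0$ such
that, whenever $0<r_*<r_0$, there is a non-real dipolar eigenvalue $\lambda_1$
with
\[
\big|\lambda_1-(2-\sqrt3)k-i\omega\big|<\delta .
\]

{\rm(ii)} Let $\lambda_1$ be a dipolar eigenvalue with $\re\lambda_1>0$, and let
$a\in\mathbb C^3\setminus\{0\}$. Then the nonlinear problem has a smooth
solution $(V,\zeta)$ on a time interval $(-\infty,T]$ such that, as
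$t\to-\infty$,
\[
\zeta(t,\theta)=\re\big(e^{\lambda_1t}a\cdot\theta\big)
+O\big(e^{\frac32t\re\lambda_1}\big),\qquad
\|(V,\zeta)(t)\|_{C^j}\to0\quad\text{for every } j.
\]
\end{thm}

\begin{rmk}
Part {\rm(ii)} implies nonlinear instability. The states at times $t\to-\infty$
are compatible initial data, arbitrarily close to the steady shock in every
$C^j$, and all of them evolve into the same non-spherical shock. A real vector
$a$ gives sloshing along an axis, and $a=(1,i,0)$ gives a spiral. For cold free
fall and small $r_*$ both theorems apply, so the instability breaks the symmetry
of a radially stable flow.
\end{rmk}

\begin{rmk}
The reduction in Lemma \ref{reduce}, the exponents $1\pm\sqrt{1+\ell(\ell+1)}$
at the center, and the resulting prediction of dipolar growth go back to the
formal analysis in \cite{F02,F24}. The contribution of Theorem \ref{T2} is a
proof of that prediction for the exact equations, together with the passage to
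nonlinear solutions.
\end{rmk}

\begin{rmk}
We give no numerical value for $r_0$, and we do not claim that the dipole is the
fastest growing mode. Neutrino heating and cooling are not included.
\end{rmk}

Section 2 fixes the domain and derives the linearized equations. Section 3
proves the dissipation identity and Theorem \ref{T1}. Section 4 constructs the
growing modes and the solutions of Theorem \ref{T2}.

\section{Transformation of the Problem}

From now on $u$ and $c$ refer to the steady subsonic flow, and $\nabla,\Delta$
act on $S^2$. Set
\[
M:=\frac{|u|}{c},\qquad y:=M^2,\qquad \tau(r):=\int_r^{r_s}\frac{dr'}{|u|},
\qquad \tau_*:=\tau(r_*).
\]
Thus $\partial_\tau=u\partial_r$, and the shock lies at $\tau=0$.

By \eqref{steady}, the functions $P:=rc^2$ and $Q:=|u|/r$ satisfy
\[
3P+\tfrac12r^3Q^2=\mu+Br,\qquad QP^3=\text{const}.
\]
Since $u^2<c^2$, $P$ stays between positive constants. Hence $Q$ is bounded and
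$P\to\mu/3$ as $r\to0$. By the implicit function theorem $P$ and $Q$ are
analytic at $r=0$, with $Q(0)=k$. In particular,
\begin{equation}\label{center}
y=O(r^3),\qquad \tau=-k^{-1}\log r+\tau_1(r),\quad \tau_1\ \text{analytic}.
\end{equation}

The change of variables \eqref{defV} replaces $\partial_r$, $\partial_t$,
$\nabla$ by
\[
\frac{\partial_x}{1+\chi'\zeta},\qquad
\partial_t-\frac{\chi\zeta_t}{1+\chi'\zeta}\partial_x,\qquad
\nabla-\frac{\chi\nabla\zeta}{1+\chi'\zeta}\partial_x .
\]
Since $\bar U(r)$ is an exact solution, the problem becomes
\begin{equation}\label{NL}
\left\{\begin{aligned}
&\mathscr LV=\mathscr Q(x,V,\zeta,\zeta_t,\nabla\zeta)\,(V,V_x,\nabla V),\\
&V=\mathscr G(\zeta,\zeta_t,\nabla\zeta)\quad\text{at } x=r_s,\qquad
u_r-u=0\quad\text{at } x=r_* .
\end{aligned}\right.
\end{equation}
Here $\mathscr L$ is the linearization of \eqref{euler} at $\bar U$, and
$\mathscr G$ comes from \eqref{RH}. The functions $\mathscr Q$ and $\mathscr G$
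vanish at the steady state. They commute with rotations, and they are
polynomials in tangent vectors with coefficients analytic in the scalar
arguments (among them $|\nabla\zeta|^2$). The coefficient of $V_x$ in
$\mathscr L$ is invertible because $0<M<1$.

In the linearized problem we write $r$ for $x$, and use the unknowns
\[
\eta:=\frac{\delta p}{\gamma p},\qquad q:=\frac{\delta u_r}{u},\qquad
\sigma:=\frac94\,\delta S,\qquad
r\,\delta\bu_T=\nabla\psi+\theta\times\nabla\psi^\perp,
\]
together with
\begin{equation}\label{mb}
m:=\eta+q,\quad b:=c^2\eta+u^2q,\qquad\text{so that}\quad
q=\frac{m-b/c^2}{1-y},\quad \eta=\frac{b/c^2-ym}{1-y}.
\end{equation}
The equation $\mathscr LV=0$ reads
\begin{equation}\label{lin}
\begin{aligned}
&\eta_t+m_\tau+r^{-2}\Delta\psi=0,&&\qquad u^2q_t+b_\tau+(c^2)_\tau\sigma=0,\\
&\psi_t+\psi_\tau+c^2\eta=0,&&\qquad
\sigma_t+\sigma_\tau=0,\qquad \psi^\perp_t+\psi^\perp_\tau=0 .
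\end{aligned}
\end{equation}
The inner condition is $q=0$ at $\tau=\tau_*$. At the steady shock define
\[
\ep:=\frac{\rho_-}{\rho_+}=\frac{u_+}{u_-},\qquad J:=u_+-u_->0,\qquad
g:=\frac{\mu}{r_s^2}-\frac{2u_+u_-}{r_s}.
\]
Linearize the continuity of the tangential velocity, of $v^2/2+3c^2$, of
$p+\rho v^2$ and of $\rho v$. The displacement $\zeta$ itself enters the last
three only through $\partial_r(p+\rho u^2)=-2\rho u^2/r-\mu\rho/r^2$. The
result, at $\tau=0$, is
\begin{equation}\label{linRH}
\begin{aligned}
&\psi=-J\zeta,\qquad\psi^\perp=0,\qquad b+c^2\sigma=J\zeta_t,\\
&b=(1-\ep)\big(|u|\zeta_t+g\zeta\big),\qquad
m=\frac\sigma3-\frac{1-\ep}{|u|}\,\zeta_t .
\end{aligned}
\end{equation}

Take $\zeta=e^{\lambda t}$ times a spherical harmonic of degree $\ell$, and let
$\Lambda:=\ell(\ell+1)$. Then \eqref{lin}, \eqref{linRH} is an initial value
problem in $\tau$, whose solution is entire in $\lambda$. (For $\ell=0$, $\psi$
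is only an auxiliary function.) The eigenvalues of degree $\ell$ are the zeros
of
\[
D_\ell(\lambda):=q(\tau_*).
\]
With $\nu:=m+\sigma$, and since $(1-\ep)|u_+|=\ep J$, the initial values satisfy
\begin{equation}\label{data}
\begin{gathered}
\psi(0)=-J,\qquad c^2\sigma(0)=(1-\ep)(J\lambda-g),\\
b(0)=\ep J\lambda+O(1),\qquad u^2\nu(0)=-\alpha J\lambda+O(1),
\end{gathered}
\end{equation}
where the terms $O(1)$ do not depend on $\lambda$. The constant is
$\alpha:=\ep-\gamma y(1-\ep)$. The relation $p_+-p_-=\rho_+|u_+|J$ shows that
$\alpha=\ep p_-/p_+\ge0$.

\begin{lem}\label{reduce}
The solution of this initial value problem satisfies
$\sigma=\sigma(0)e^{-\lambda\tau}$, $\ b+c^2\sigma=-\lambda\psi$, and
\begin{equation}\label{red}
\begin{gathered}
\psi_\tau=\frac{\lambda y\psi+u^2\nu}{1-y}+c^2\sigma,\qquad
\nu_\tau=\Big(\frac{\lambda^2}{c^2(1-y)}+\frac{\Lambda}{r^2}\Big)\psi
+\frac{\lambda y\nu}{1-y},\\
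(1-y)q=\nu+\lambda\psi/c^2 .
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
By \eqref{lin}, $\lambda+\partial_\tau$ annihilates $b+c^2\sigma+\lambda\psi$.
By \eqref{linRH} this quantity vanishes at $\tau=0$, so it vanishes identically.
Consequently $\psi_\tau=u^2q+c^2\sigma$. Also
$\nu_\tau=-\lambda(\eta+\sigma)+\Lambda\psi/r^2$. Eliminating $q$ and $\eta$ by
\eqref{mb} gives \eqref{red}.
\end{proof}

\section{Proof of the Radial Stability Theorem}

In this section $\ell=0$ and the upstream flow is cold free fall. Choose units
with $r_s=|u_+(r_s)|=1$. Then, at the shock,
\[
\ep=\tfrac17,\quad J=6,\quad c^2=8,\quad \mu=\tfrac{49}2,\quad g=\tfrac{21}2,
\qquad k=\big(\tfrac{48}{49}\big)^3=0.94001\ldots,
\]
and \eqref{linRH} gives
\begin{equation}\label{colddata}
\sigma(0)=\tfrac9{14}\big(\lambda-\tfrac74\big),\qquad
b(0)+8\sigma(0)=6\lambda,\qquad m(0)+\sigma(0)=-\tfrac32 .
\end{equation}

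\subsection{Linear Estimate.}
Since $B=0$, \eqref{steady} implies
\[
rc^2(6+y)=2\mu,\qquad |u|/r=k(1+y/6)^3,\qquad yc^6=\text{const}\,(6+y)^4 .
\]
Put $\kappa:=(\log c^2)_\tau$. Differentiating these relations, we find
\begin{equation}\label{kappa}
y_\tau=-\kappa\,\frac{y(6+y)}{2-y},\qquad
\kappa=k\,\frac{(1+y/6)^3(1-y/2)}{1-y}.
\end{equation}
So $y$ decreases from $1/8$. The function $Z:=|u|c$ decreases from $\sqrt8$,
because $Z^6$ is a multiple of $y(6+y)^8$. The numerator in the formula for
$\kappa$ lies between $1-y$ and $1$. Therefore
\begin{equation}\label{w}
0\le w:=c^2(\kappa-k)\le\kappa u^2 .
\end{equation}

The multiplier of \cite{RXX} is the time derivative of the mass potential, which
here is $-m$. The entropy term $(c^2)_\tau\sigma$ is too large for a direct use
of it, since $c^2\to\infty$ at the center. We first subtract the pressure wave
that travels with the entropy. This replaces the coefficient $(c^2)_\tau$ by the
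small integrable weight $w$.

\begin{lem}\label{identity}
For $\lambda\ne k$ define
\[
\te:=\eta-\frac{k\sigma}{\lambda-k},\quad \tm:=\te+q,\quad \tb:=c^2\te+u^2q,
\quad \Gamma:=\frac{9\lambda(\lambda-7/4)}{14(\lambda-k)} .
\]
Then
\begin{gather}
\tm_\tau=-\lambda\te,\qquad \tb_\tau=-\lambda u^2q-\Gamma we^{-\lambda\tau},
\label{split}\\
\tm(0)=-\tfrac32-\Gamma,\qquad \tb(0)=6\lambda-8\Gamma .\label{splitdata}
\end{gather}
If $D_0(\lambda)=0$, then
\begin{equation}\label{diss}
\re\lambda\int_0^{\tau_*}\! e\,d\tau+c^2|\te|^2(\tau_*)+\mathcal D
=-\re\int_0^{\tau_*}\!\Gamma we^{-\lambda\tau}\,\overline{\tm}\,d\tau,
\end{equation}
where $e:=(c^2-u^2)|\te|^2+u^2|\tm|^2\ge0$ and
$\mathcal D:=-\re\big(\tb\,\overline{\tm}\big)(0)$.
\end{lem}

\begin{proof}
Since $\sigma_\tau=-\lambda\sigma$,
\[
(c^2)_\tau\sigma+\frac{k(c^2\sigma)_\tau}{\lambda-k}
=\frac{\lambda c^2(\kappa-k)\sigma}{\lambda-k}=\Gamma we^{-\lambda\tau}.
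\]
This proves \eqref{split}, and \eqref{splitdata} follows from \eqref{colddata}.
Now $u^2q\,\overline{\tm}+\te\,\overline{\tb}=e$. Hence
\[
\partial_\tau\re(\tb\,\overline{\tm})=-e\,\re\lambda
-\re(\Gamma we^{-\lambda\tau}\overline{\tm}).
\]
Integrate, and note that $\tb\,\overline{\tm}=c^2|\te|^2$ where $q=0$.
\end{proof}

\begin{lem}\label{nozero}
For every $\tau_*\ge0$, $D_0$ has no zero with $\re\lambda\ge0$.
\end{lem}

\begin{proof}
Step 1. Control of the entropy term. Let $\re\lambda\ge0$, $\lambda\ne k$, and
$X:=(\tb,Z\tm)$. By \eqref{mb} and \eqref{split},
\[
X_\tau=\frac{\lambda}{1-y}\begin{pmatrix}y&-M\\-M&y\end{pmatrix}X
+\begin{pmatrix}-\Gamma we^{-\lambda\tau}\\ Z_\tau\tm\end{pmatrix}.
\]
The symmetric matrix, divided by $1-y$, has largest eigenvalue $M/(1-M)<1$. Also
$Z_\tau<0$. Therefore
\begin{equation}\label{sonin}
e^{-\tau\re\lambda}|X(\tau)|\le\sqrt{8H}+|\Gamma|\int_0^\tau w\,d\tau',\qquad
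H:=|\tm(0)|^2+\tfrac18|\tb(0)|^2 .
\end{equation}
Use $\xi:=8y\in(0,1]$ as variable. We have $\kappa\,d\tau\le|d\xi|/(3\xi)$ by
\eqref{kappa}, and $c^2\le8\xi^{-1/3}$. Then \eqref{w} gives
\[
\int_0^\tau w\,d\tau'\le\tfrac12(1-\xi^{2/3}),\qquad
\frac wZ\,d\tau\le\frac{\xi^{-1/2}}{3\sqrt8}\,|d\xi| .
\]
If $D_0(\lambda)=0$, insert $|\tm|\le|X|/Z$ and \eqref{sonin} in \eqref{diss} to
get
\begin{equation}\label{crit}
\mathcal D\le\frac23|\Gamma|\sqrt H+\frac{4|\Gamma|^2}{21\sqrt8}
\le\frac47|\Gamma|^2+\frac29H .
\end{equation}

Step 2. High frequencies. As $|\lambda|\to\infty$,
\[
\mathcal D\sim\tfrac{27}{49}|\lambda|^2,\qquad
|\Gamma|^2\sim\tfrac{81}{196}|\lambda|^2,\qquad
H\sim\tfrac{99}{196}|\lambda|^2 .
\]
These violate \eqref{crit}. So the zeros with $\re\lambda\ge0$ lie in a disc
independent of $\tau_*$.

Step 3. The imaginary axis. Let $\lambda=i\omega$, $s:=\omega^2/(k^2+\omega^2)$
and $d:=7/4-k$. Then
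\[
\re\Gamma=-\tfrac9{14}ds,\qquad \omega\im\Gamma=\tfrac9{14}(\omega^2+dks).
\]
From \eqref{splitdata} we compute
\begin{align*}
|\Gamma|^2&=\tfrac{81}{196}\big(\omega^2+d(\tfrac74+k)s\big)
\le0.414\,\omega^2+0.901\,s,\\
\mathcal D&=-12\re\Gamma+6\omega\im\Gamma-8|\Gamma|^2
=\tfrac{27}{49}\big(\omega^2+d(\tfrac72+k)s\big)\ge0.55\,\omega^2+1.98\,s,\\
H&=\tfrac94+\tfrac92\omega^2+3\re\Gamma-12\omega\im\Gamma+9|\Gamma|^2
\le2.25+0.506\,\omega^2+0.669\,s .
\end{align*}
Thus \eqref{crit} forces $0.2\,\omega^2+1.31\,s\le0.5$. This is false for
$|\omega|\ge3/4$, where $s>0.38$.

For $|\omega|\le3/4$ we have $s\le0.39$, $|\Gamma|\le0.77$ and $\sqrt H\le1.68$.
So $|\tm(0)|\ge0.73$, and $|X|\le5.2$ by \eqref{sonin}. By \eqref{mb},
\[
|\tm_\tau|=|\omega\te|\le\frac34\cdot\frac{\sqrt{1+y}}{1-y}\cdot\frac{|X|}{c^2}
\le\frac{5.2\,k}{c^2}\le-5.2\,\partial_\tau\Big(\frac1{c^2}\Big).
\]
Hence, for all $\tau$,
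\[
(1-y)|q|\ge|\tm|-\frac{|\tb|}{c^2}
\ge0.73-5.2\Big(\frac18-\frac1{c^2}\Big)-\frac{5.2}{c^2}>0 .
\]

Step 4. Continuation in $\tau_*$. By Steps 2 and 3 and the argument principle,
the number of zeros in the right half plane does not depend on $\tau_*$. For
$\tau_*=0$, \eqref{colddata} gives $D_0(\lambda)=-\frac67(\lambda+2)$. So the
number is zero.
\end{proof}

\subsection{Uniform A Priori Estimates.}
Smooth compatible data yield a unique local smooth solution of the radial
problem, and it continues as long as $V$ stays small in $C^1$ and $\zeta$ stays
small \cite{LY}. It remains to bound
\[
E:=\|V\|_{H^2}+|\zeta|,\qquad E_0:=\|V\|_{L^2}+|\zeta| .
\]
Use $\tau=\tau(x)$ as the space variable. After a linear change of unknowns,
\[
V_1=Z^{-1/2}(b+Zm),\qquad V_2=Z^{-1/2}(b-Zm),\qquad V_3=\sigma,
\]
and \eqref{NL} reads $V_t+\bA V_\tau+\bB V=0$. The matrices depend smoothly on
$(\tau,V,\zeta,\zeta_t)$. A computation from \eqref{lin}, as in Step 1 above,
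shows that at the steady state
\[
\bA=\operatorname{diag}(A_1,A_2,A_3)=\operatorname{diag}(1+M^{-1},1-M^{-1},1),
\qquad \bB=(B_{ij}),\quad B_{ii}=0 .
\]
The acoustic energy flux is $V_1^2-V_2^2=4bm$.

\begin{prop}\label{damp}
There are $\beta_1,C>0$ such that, as long as $E$ is small,
\begin{equation}\label{dampest}
E(t)^2\le Ce^{-\beta_1t}E(0)^2+CE_0(t)^2
+C\int_0^te^{-\beta_1(t-t')}E_0(t')^2\,dt' .
\end{equation}
The same holds for the linearized problem, with no smallness.
\end{prop}

\begin{proof}
Let $E_1:=\|V\|_{C^1}+|\zeta|$. The shock condition can be solved for $\zeta_t$
in terms of $\zeta$ and $V_2$. Hence $|\zeta_t|+|\zeta_{tt}|\le CE_1$. Let $L$
be a smooth matrix with $L\bA L^{-1}=\operatorname{diag}(\hat A_i)$ and $L=I$ at
the steady state. Set
\[
z_i:=(LV_{tt})_i+\sum_{j\ne i}\frac{B_{ij}}{1-A_i/A_j}\,\partial_tV_j .
\]
The sum is a compensator of Kawashima type (compare \cite{RZ}). Up to lower
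order and quadratic terms,
$(\partial_t+A_i\partial_\tau)\partial_tV_j=(1-A_i/A_j)\partial_t^2V_j$. So the
sum cancels the coupling by $\bB$ in the twice differentiated system, and
\begin{equation}\label{zeq}
\|\partial_tz_i+\hat A_i\partial_\tau z_i\|_{L^2}
\le CE_1+CE\big(E+|\zeta_{ttt}|\big).
\end{equation}
Define
\[
\mathcal E:=\sum_i\int_0^{\tau_*}\frac{\varpi_iz_i^2}{|A_i|}\,d\tau,\qquad
(\varpi_1,\varpi_2,\varpi_3):=(e^{-h\tau},e^{h\tau},he^{-\tau}),
\]
with $h>0$ small. The weights decrease in the direction of propagation, which
contributes $-2\beta_1\mathcal E$ to $\mathcal E'$ for some $\beta_1>0$. Up to
relative errors $O(E)$ the boundary terms are $f(0)-f(\tau_*)$, where
$f:=\varpi_1z_1^2-\varpi_2z_2^2+\varpi_3z_3^2$.

At $\tau=0$, \eqref{colddata} shows that the leading part of $(b,m,\sigma)_{tt}$
is $(\frac67,-\frac9{14},\frac9{14})\zeta_{ttt}$. For small $h$ and $E$ this
gives $f(0)\le-2\zeta_{ttt}^2+CE_1^2$. At $\tau=\tau_*$ the condition $q=0$ says
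that $V_2=\frac{1-M}{1+M}V_1$, so $f(\tau_*)\ge C^{-1}|z|^2-CE_1^2$. These signs
absorb the boundary errors and the term $\zeta_{ttt}$ in \eqref{zeq}. Therefore
\[
\mathcal E'+\tfrac32\beta_1\mathcal E\le CE_1^2+CE^3 .
\]
By interpolation, $E_1\le\delta E+C_\delta E_0$ for any $\delta>0$. Since $\bA$
is invertible, the equation shows that $\mathcal E+E_0^2$ is equivalent to
$E^2$. Hence $\mathcal E'+\beta_1\mathcal E\le CE_0^2$, which gives
\eqref{dampest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The linearized boundary conditions give $\zeta_t,V_1,V_3$ at $\tau=0$ in terms
of $\zeta,V_2$, and $V_2$ at $\tau_*$ in terms of $V_1$. Integration along
characteristics thus defines a strongly continuous semigroup $e^{t\mathscr A}$
on the space $\mathbf X_0$ with norm $E_0$. The domain $\mathbf X_2$ of
$\mathscr A^2$ has norm equivalent to $E$ and is compactly embedded in
$\mathbf X_0$. By Proposition \ref{damp},
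\[
\|e^{t\mathscr A}W\|_{\mathbf X_2}\le Ce^{-\beta_1t/2}\|W\|_{\mathbf X_2}
+C_t\|W\|_{\mathbf X_0}.
\]
Hennion's theorem \cite{H} states that an inequality
$\|T^nW\|_{\mathbf X_2}\le Ca^n\|W\|_{\mathbf X_2}+C_n\|W\|_{\mathbf X_0}$, with
such a compact embedding, bounds the essential spectral radius of $T$ by $a$. So
any spectrum of $e^{\mathscr A}$ of modulus at least one consists of eigenvalues
of finite multiplicity. As in \cite{RXX}, such an eigenspace is invariant under
the semigroup, and so contains an eigenvector of $\mathscr A$ with
$\re\lambda\ge0$. Lemma \ref{nozero} excludes this. Hence $e^{t\mathscr A}$
decays exponentially on $\mathbf X_2$. It does so on $\mathbf X_0$ as well,
because $\mathscr A^2$ is an isomorphism that commutes with it.

For a nonlinear solution let $G(t)$ be $\mathscr G$ minus its linear part. Then
$|G|+|G_t|\le CE^2$. The pair $(V-\chi G,\zeta)$ satisfies the linearized
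boundary conditions, and the linearized equations with a source of size $CE^2$
in $L^2$. By Duhamel's formula, for some $\beta_2>0$,
\[
E_0(t)\le Ce^{-\beta_2t}E(0)+CE(t)^2+C\int_0^te^{-\beta_2(t-t')}E(t')^2\,dt' .
\]
Fix $0<\beta<\min(\beta_1/2,\beta_2)$ and let
$\Theta(t):=\sup_{t'\le t}e^{\beta t'}E(t')$. The last inequality and
\eqref{dampest} give $\Theta\le CE(0)+C\Theta^2$. For small $E(0)$ it follows by
continuity that $\Theta\le2CE(0)$ for as long as the solution exists. It
therefore exists for all time.
\end{proof}

\section{Proof of the Instability Theorem}

We return to a general standing accretion shock.

\subsection{Growing Modes.}
Let $\ell=1$, so that $\Lambda=2$. Put $z:=\lambda/k$ and $Y:=(\psi,ru\nu)$. By
\eqref{center} and \eqref{red},
\begin{equation}\label{fuchs}
rY_r=\left[\begin{pmatrix}0&1\\2&2\end{pmatrix}+r\bA_1(r,\lambda)\right]Y
+r^{z-1}\begin{pmatrix}f(r,\lambda)\\0\end{pmatrix},\qquad
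f:=-\frac PQ\,\sigma(0)e^{-\lambda\tau_1(r)} .
\end{equation}
Here $\bA_1$ and $f$ are analytic at $r=0$ and entire in $\lambda$. By
\eqref{data}, $f(0,\lambda)\ne0$ for non-real $\lambda$. The eigenvalue
condition is
\begin{equation}\label{disp}
Y_2+\lambda\,\frac{ru}{c^2}\,Y_1=0\quad\text{at } r=r_*,\qquad
\text{where}\quad\frac{ru}{c^2}=O(r^3).
\end{equation}

The exponents of \eqref{fuchs} at $r=0$ are $1\pm\sqrt3$, and their difference
is not an integer. The method of Frobenius gives homogeneous solutions
\[
Y^\pm=r^{1\pm\sqrt3}\big((1,1\pm\sqrt3)+O(r)\big),
\]
entire in $\lambda$. Let $\mathcal U$ be the set of $\lambda$ with
$z+j\ne2\pm\sqrt3$ for all integers $j\ge0$. It is open and connected. For
$\lambda\in\mathcal U$ the same method gives a particular solution
\[
Y^0=r^{z-1}\big((e_1,e_2)+O(r)\big),\qquad
e_2(\lambda)=\frac{2f(0,\lambda)}{(z-2)^2-3},
\]
analytic in $\lambda$. The remainders are locally uniform on $\mathcal U$. The
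solution with the data \eqref{data} is
\begin{equation}\label{decomp}
Y=Y^0+C_+(\lambda)Y^++C_-(\lambda)Y^-,
\end{equation}
where $C_\pm$ are analytic on $\mathcal U$ and do not depend on $r_*$.

\begin{lem}\label{Cminus}
$C_-$ is not identically zero.
\end{lem}

\begin{proof}
Let $\lambda\in\mathcal U$ be real and large. By \eqref{data}, $\sigma>0$, while
$b(0)$ and $-m(0)=\sigma(0)-\nu(0)$ are at least $\lambda/C$. From \eqref{lin}
and Lemma \ref{reduce},
\[
b_\tau=-\lambda u^2q-(c^2)_\tau\sigma,\qquad
-m_\tau=\lambda\eta+\frac{2(b+c^2\sigma)}{\lambda r^2}.
\]
As long as $m<0<b$, \eqref{mb} gives $q<0<\eta$. On such an interval $m$
decreases, and
\[
b\ge b(0)-\int_0^\infty|(c^2)_\tau|\,\sigma\,d\tau
\ge b(0)-C\lambda\int_0^\infty e^{(k-\lambda)\tau}d\tau\ge\tfrac12b(0).
\]
So these inequalities hold for all $\tau$. If $C_-(\lambda)$ were zero, then
\eqref{decomp} would give $\psi\to0$ as $r\to0$. Since
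$c^2\sigma=O(r^{z-1})$, we would get $b=-\lambda\psi-c^2\sigma\to0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}{\rm(i)}]
Let $\lambda_0:=(2-\sqrt3)k+i\omega$. By Lemma \ref{Cminus}, after an
arbitrarily small change of $\omega$ we may assume that $\omega\ne0$ and
$C_-(\lambda_0)\ne0$. Also $e_2(\lambda_0)\neq0$. Insert \eqref{decomp} in
\eqref{disp} and divide by $r_*^{1-\sqrt3}$. Uniformly for $\lambda$ near
$\lambda_0$, the condition becomes
\[
r_*^{\,z-2+\sqrt3}\big(e_2(\lambda)+O(r_*)\big)+(1-\sqrt3)C_-(\lambda)+O(r_*)=0 .
\]
Let $l:=\log(1/r_*)$ and $\lambda=\lambda_0+k\xi/l$. Uniformly for bounded
complex $\xi$, this reads
\[
e^{-i\omega l/k}e_2(\lambda_0)\,e^{-\xi}-(\sqrt3-1)C_-(\lambda_0)+O(1/l)=0 .
\]
Without the error term there is a root $\xi_0$ with $|\im\xi_0|\le\pi$ and with
real part independent of $l$. On the circle $|\xi-\xi_0|=1$ the main terms have
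modulus $(\sqrt3-1)|C_-(\lambda_0)||e^{\xi_0-\xi}-1|$, which is bounded below
independently of $l$. For large $l$, Rouch\'e's theorem gives an exact root
inside this circle. Thus $D_1$ has a zero at distance $O(1/l)$ from $\lambda_0$.
\end{proof}

\subsection{Resolvent Estimate.}
Now fix $r_*$. A tensor field on $S^2$ has {\it degree at most $N$} if it lies
in the sum of the representations of $SO(3)$ with $\ell\le N$. For scalars this
means spherical harmonics of degree at most $N$. For tangent vectors it means
$\nabla\psi+\theta\times\nabla\psi^\perp$ with such potentials. We write
$|\cdot|$ for the $H^2(S^2)$ norm. On fields of degree at most $N$, the operator
$\nabla$ preserves the degree and has norm at most $CN$. Degrees add under
products, and $|fg|\le C|f||g|$.

Let $\mathscr G'$ be the linear part of $\mathscr G$. Replace $\partial_t$ by
$\lambda$ and consider
\begin{equation}\label{res}
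\mathscr LV=F,\qquad V-\mathscr G'(\zeta,\lambda\zeta,\nabla\zeta)=G\ \ \text{at }
\tau=0,\qquad q=0\ \ \text{at }\tau=\tau_* .
\end{equation}
For each harmonic, integration from $\tau=0$ leaves one scalar equation, of the
form $D_\ell(\lambda)\zeta=\text{data}$. So for data of degree at most $N$ there
is a solution operator $\mathscr R(\lambda)$, analytic in $\lambda$ away from
the zeros of $D_0,\dots,D_N$.

\begin{lem}\label{resolvent}
Let $\Omega$ be a compact subset of $\{\re\lambda>0\}$. There are $N_0$ and $C$
such that, for $N\ge N_0$, $\lambda\in N\Omega$ and $\ell\le N$, we have
$D_\ell(\lambda)\ne0$. For data of degree at most $N$,
\begin{equation}\label{resest}
N\sup_x|V|+\sup_x|V_x|+N^2|\zeta|\le C\big(\sup_x|F|+N|G|\big).
\end{equation}
In particular no $D_\ell$ vanishes identically.
\end{lem}

\begin{proof}
For one harmonic use the unknowns
$V=(\eta,q,\sqrt\Lambda\psi,\sqrt\Lambda\psi^\perp,\sigma)$. When $\ell=0$ the
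third and fourth decouple and may be set to zero. By \eqref{lin} and
\eqref{linRH},
\[
V_\tau=N\bA V+O(1)V+O(1)F,\qquad V(0)=N\zeta\,\mathbf g+O(1)\zeta+O(1)G .
\]
The matrix $\bA$ and the vector $\mathbf g$ are smooth functions of $\tau$,
$\hat\lambda:=\lambda/N\in\Omega$ and $\hat a:=\sqrt\Lambda/N\in[0,\sqrt2]$.
They are obtained by freezing the coefficients in \eqref{lin} and setting $g=0$
in \eqref{linRH}.

Step 1. The frozen problem. The eigenvalues of $\bA$ are $-\hat\lambda$, three
times, and $y\lambda'\pm s$, where
\[
\lambda':=\frac{\hat\lambda}{1-y},\qquad
s:=\Big(y\lambda'^2+\frac{\hat a^2u^2}{r^2(1-y)}\Big)^{1/2},\qquad \re s>0 .
\]
The last two are the roots $\xi$ of
$(\hat\lambda+\xi)^2=\xi^2/y-\hat a^2c^2/r^2$, so they are never purely
imaginary. By continuity from $\hat a=0$, exactly one eigenvalue,
$\xi_+=y\lambda'+s$, has positive real part. Its eigenvector has $\eta\neq0$ and
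$u^2(\hat\lambda+\xi_+)q=-c^2\xi_+\eta$. Hence $q\ne0$.

We claim that $\mathbf g$ is not in the stable subspace of $\bA$ at $\tau=0$.
Otherwise the frozen solution with data $\mathbf g$ would decay as
$\tau\to\infty$, and so would the solution $\psi$ of
$\hat\lambda\psi+\psi_\tau=-c^2\eta$, $\psi(0)=-J$. Lemma \ref{reduce} applies
to the frozen problem. It shows that $\Xi:=s\psi+u^2\nu/(1-y)$ satisfies
$\Xi_\tau=\xi_+\Xi+sc^2\sigma$. Decay forces
$\Xi(0)=-sc^2\sigma(0)/(s+\lambda')$. With the leading terms of \eqref{data}
this is
\[
\vartheta+\big(1+\alpha-(1-\ep)(1-y)\big)+\frac\alpha\vartheta=0,\qquad
\vartheta:=\frac s{\lambda'} .
\]
Now $\vartheta^2=y+\hat a^2u^2(1-y)/(r\hat\lambda)^2$ avoids $(-\infty,0]$, and
$\vartheta>0$ for real $\hat\lambda$. So $\re\vartheta>0$. Since $\alpha\ge0$,
the left side has positive real part. This proves the claim, which is the
Lopatinski condition of \cite{Majda}.

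Step 2. Variable coefficients. Let $\Pi(\tau)$ be the stable spectral projection
of $\bA$. The propagator $\Phi$ of $N\bA+[\Pi_\tau,\Pi]$ intertwines the
projections. Along its solutions in the range of $\Pi$, the Hermitian form
$\int_0^\infty|e^{\xi\bA}\Pi V|^2d\xi$ has derivative at most $(C-N)|V|^2$. The
complementary part is treated in the same way, backward in $\tau$. So for large
$N$ and $\tau\ge\tau'$,
\[
|\Phi(\tau,\tau')\Pi(\tau')|+|\Phi(\tau',\tau)(I-\Pi(\tau))|
\le Ce^{-N(\tau-\tau')/C}.
\]
Write $V^s:=\Pi V$, $V^u:=V-V^s$, and $K:=N^{-1}\sup(|F|+|V|)$. Integrating
$V^s$ from $0$ and $V^u$ from $\tau_*$ gives
\[
\sup|V|\le C\big(|V^s(0)|+|V^u(\tau_*)|+K\big),\qquad
|V^u(0)|+|V^s(\tau_*)|\le CK .
\]
By Step 1 and compactness of the parameter set, the boundary conditions give
\[
|V^u(\tau_*)|\le C|V^s(\tau_*)|,\qquad
|V^s(0)|+N|\zeta|\le C\big(|V^u(0)|+|\zeta|+|G|\big).
\]
For large $N$ we conclude that
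$\sup|V|+N|\zeta|\le C(N^{-1}\sup|F|+|G|)$. The equation then bounds $V_x$. In
particular solutions are unique, so $D_\ell(\lambda)\ne0$.

On fields of degree at most $N$, each operator used above is an orthogonal sum,
over the harmonics, of matrices obeying the same bounds. The argument therefore
applies without change when $|\cdot|$ is the $H^2(S^2)$ norm.
\end{proof}

\subsection{Nonlinear Solutions.}
We construct the solution as a series in growing exponentials, as in Lyapunov's
first method. Finite expansions of this kind are used to prove instability in
\cite{Grenier}. Here the full series converges. The term of order $N$ has degree
at most $N$ and growth rate comparable to $N$, and in that range \eqref{resest}
gains one derivative.

\begin{proof}[Proof of Theorem \ref{T2}{\rm(ii)}]
Step 1. The spaces. For $h\ge0$ let
\[
\Omega(h):=\{\lambda:\ |\re\lambda-\re\lambda_1|\le h,\
|\im\lambda|\le|\im\lambda_1|+h\}.
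\]
Take $N_0\ge2$ from Lemma \ref{resolvent} for $\Omega(\frac14\re\lambda_1)$.
Choose $0=h_1<h_2<\dots<h_{N_0}=\frac14\re\lambda_1$, let $h_N:=h_{N_0}$ for
$N>N_0$, and put $\Omega_N:=\Omega(h_N)$.

We consider sequences $f=(f_N)_{N\ge1}$, in which $f_N$ is a measure of bounded
variation on $N\Omega_N$. Its values are fields of degree at most $N$,
continuous in $x$, with norm $\sup_x|\cdot|$. (Boundary quantities do not depend
on $x$.) The sequence represents the function
\begin{equation}\label{series}
f(t)=\sum_{N\ge1}\int e^{\lambda t}\,df_N(\lambda),\qquad t\le0,
\end{equation}
and its norms are $\|f\|_j:=\sum_NN^j\operatorname{Var}f_N$. Products correspond
to convolution in $N$ and $\lambda$, so $\|fg\|_j\le C\|f\|_j\|g\|_j$ for
$j=0,1$. The operators $\partial_t$ and $\nabla$ cost one power of $N$. Since
the sets $\Omega_N$ are convex and increasing, a product satisfies
\begin{equation}\label{supp}
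(fg)_1=0,\qquad \operatorname{supp}(fg)_N\subset N\Omega_{N-1}\quad(N\ge2).
\end{equation}

Let $\mathbf X$ be the Banach space of pairs $(V,\zeta)$ with norm
$\|V\|_1+\|V_x\|_0+\|\zeta\|_2$. Let $\mathbf Y$ be the space of pairs $(F,G)$
with supports as in \eqref{supp} and norm $\|F\|_0+\|G\|_1$. In both we keep
only the elements invariant under complex conjugation, which represent real
functions. The nonlinear terms of \eqref{NL},
\[
\mathscr N(V,\zeta):=\big(\mathscr Q\,(V,V_x,\nabla V),\
\mathscr G-\mathscr G'\big),
\]
are convergent power series beginning with quadratic terms. By the product
estimates, $\mathscr N$ maps a small ball of radius $\varrho$ in $\mathbf X$ to
$\mathbf Y$, with Lipschitz constant at most $C\varrho$.

Step 2. A right inverse. We define $\mathscr S:\mathbf Y\to\mathbf X$, solving
the linearized problem with source $F$ and boundary data $G$, for each $N$
separately. For $N>N_0$, multiply the measure $(F_N,G_N)$ by
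$\mathscr R(\lambda)$. By \eqref{resest} this is bounded uniformly in $N$.

For $2\le N\le N_0$ there may be resonances. Choose $h\in(h_{N-1},h_N)$ so that
the boundary $\mathcal C$ of $N\Omega(h)$ avoids the zeros of $D_0,\dots,D_N$.
This is possible because these zeros are isolated. To the data
$e^{\lambda t}(F,G)$, with $\lambda\in N\Omega_{N-1}$, assign
\[
\frac1{2\pi i}\oint_{\mathcal C}e^{\lambda't}\,\mathscr R(\lambda')(F,G)\,
\frac{d\lambda'}{\lambda'-\lambda},
\]
and extend to measures by integration. By Cauchy's formula this solves the
linearized problem with the given data. It is represented by a measure on
$\mathcal C\subset N\Omega_N$. Only finitely many $N$ are treated in this way,
so $\mathscr S$ is bounded. It commutes with conjugation.

Step 3. The fixed point. For $T>0$ let $W_T\in\mathbf X$ be the real linear
solution with $\zeta=\re(e^{\lambda_1(t-T)}a\cdot\theta)$. It has only the
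component $N=1$, and its norm tends to zero as $T\to\infty$. For large $T$ the
contraction principle gives a small solution of
\[
W=W_T+\mathscr S\mathscr N(W),\qquad W=(V,\zeta)\in\mathbf X .
\]
Evaluation by \eqref{series} respects products and derivatives, so $W$ solves
\eqref{NL} for $t\le0$. By \eqref{supp}, its component $N=1$ is $W_T$.

On $N\Omega_N$ we have $|e^{\lambda t}|\le e^{\frac34Nt\re\lambda_1}$ for
$t\le0$. For $t\le-1$ the series for $V$, $V_x$ and $\zeta$ may therefore be
differentiated any number of times in $t$ and $\theta$. The terms with $N\ge2$
contribute $O(e^{\frac32t\re\lambda_1})$. Since the coefficient of $V_x$ in
\eqref{NL} is invertible, all derivatives in $x$ exist as well, and they tend to
zero as $t\to-\infty$. The discontinuity is a small perturbation of the steady
shock, so it satisfies the entropy condition. A translation in time completes
the proof.
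\end{proof}

\end{document}
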